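\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\Tr}{\mathscr{S}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{$L^{p}(\mu)\to L^{q}(\nu)$ characterization for smooth singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

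\begin{document}

\begin{abstract}
We characterize the two weight $L^p(\mu)\to L^q(\nu)$ inequality, $1<p,q<\infty$, for the vector Riesz transforms on $\R^n$, and for all singular integrals with a smooth elliptic kernel, by square function testing on indicators of cubes. The measures are arbitrary Radon measures: no doubling, energy or geometric condition is assumed. The theorem also holds between Lorentz spaces, and thus covers weak type inequalities. As an application we characterize the two weight inequality for smooth maximal truncations, for measures without common point masses.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to solve the two weight problem in $L^p$ for smooth singular integrals on $\R^n$. The principal example is the Riesz transform, with the kernel $(x-y)/|x-y|^{d+1}$.

For dyadic models the answer is known. F. Nazarov, S. Treil and A. Volberg \cite{NTV3} showed that a well localized operator maps $L^2(\mu)$ into $L^2(\nu)$ as soon as it and its adjoint are bounded on indicators of single cubes. This Sawyer type testing is not sufficient for general exponents. E. Vuorinen \cite{V1,V2} found a substitute, the \emph{square function} (or \emph{quadratic}) \emph{testing condition}, and proved that it characterizes the $L^p(\mu)\to L^q(\nu)$ inequality for well localized operators and dyadic shifts.

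For singular integrals the literature is much less complete. The $L^2$ problem for the Hilbert transform was solved by M. Lacey, E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero \cite{LSSU,L}, and by T. Hyt\"onen \cite{H2} in the presence of common point masses. Hyt\"onen and Vuorinen \cite{HV} conjectured that square function testing gives the answer in $L^p$. Sawyer and B. Wick \cite{SW2} confirmed this for $4/3<p<4$, assuming an extended energy condition and no common point masses. In higher dimensions the monotonicity of the Hilbert kernel, on which these works rest, is not available. The $L^2$ theorems of \cite{SSU,LSSUW,LSSW} assume an energy condition, or that one measure lives on a line or a curve. The $L^p$ theorem of \cite{SW1} for Riesz transforms assumes that both measures are doubling.

We show that Vuorinen's characterization holds for the singular integrals themselves, in every dimension, for all exponents and with no side condition. Here is a simplified version of the main Theorem \ref{main}. The exact definitions are in Sections \ref{setup} and \ref{SI}.

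\begin{theorem}\label{simplified}
Let $1<p,q<\infty$ and let $\mu$ and $\nu$ be Radon measures on $\R^n$. Let $T^\mu$ be a singular integral with a smooth elliptic kernel, for instance $(x-y)/|x-y|^{d+1}$ with any $d>0$, and let $T^\nu$ be its formal adjoint. Then $T^\mu$ is bounded from $L^p(\mu)$ into $L^q(\nu)$ if and only if there is a constant $C$ such that
\begin{align*}
\Big\|\Big(\sum_i|a_iT^\mu1_{Q_i}|^2\Big)^{\frac12}\Big\|_{L^q(\nu)}
&\le C\Big\|\Big(\sum_ia_i^21_{Q_i}\Big)^{\frac12}\Big\|_{L^p(\mu)},\\
\Big\|\Big(\sum_i|a_iT^\nu1_{Q_i}|^2\Big)^{\frac12}\Big\|_{L^{p'}(\mu)}
&\le C\Big\|\Big(\sum_ia_i^21_{Q_i}\Big)^{\frac12}\Big\|_{L^{q'}(\nu)}
\end{align*}
for every dyadic lattice, all finite families of its cubes $Q_i$ and all $a_i\ge0$. The best $C$ is comparable to the norm of $T^\mu$.
\end{theorem}

Theorem \ref{main} says more. It is valid between Lorentz spaces, so that it characterizes also the weak type inequality $L^p(\mu)\to L^{q,\infty}(\nu)$. It has a version with local testing, weak boundedness and a quadratic Muckenhoupt condition without tails, and these conditions are sufficient without ellipticity. For the Hilbert transform the two versions are the characterizations proposed in \cite{HV}, and for $p=q=2$ they reduce to conditions on single cubes. Our main concern is the general case, where neither monotonicity nor orthogonality is available. In Section \ref{maximal} we apply the theorem in $\R^{n+1}$ to maximal truncations in $\R^n$.

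The proof has three parts. Random dyadic lattices and good cubes \cite{NTV2}, used with exact averaging as in \cite{H1}, reduce the problem to a dyadic model operator. A factorization argument going back to J. L. Rubio de Francia \cite{RdF} (see also \cite{KLW}) then turns the square function conditions into $L^2$ conditions with two auxiliary weights. The martingales are still those of $\mu$ and $\nu$, so this is not a reduction to the case $p=q=2$, but it does provide a Hilbert space.

The main part is the estimate for the model operator. On a small cube, the contribution of distant mass is close to a polynomial. What is orthogonal to the polynomials is a paraproduct up to summable errors; projections of this kind are familiar from the weighted Alpert wavelets of \cite{RSW}. For a general measure the polynomial part cannot be summed directly. We show that, up to a suitable stopping time, any one polynomial can be removed from the operator at a bounded cost, and we argue by induction on the dimension of the remaining space of polynomials. This induction takes the place of the energy conditions.

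\section{Set up and preliminaries}\label{setup}

Fix Radon measures $\mu,\nu$ on $\R^n$ and Lorentz spaces
\[
X=L^{p,p_1}(\mu),\qquad Y=L^{q,q_1}(\nu),\qquad 1<p,q<\infty,\quad 1\le p_1,q_1\le\infty,
\]
equipped with their usual equivalent lattice norms. Put $X'=L^{p',p_1'}(\mu)$ and $Y'=L^{q',q_1'}(\nu)$. The reader may keep in mind $X=L^p(\mu)$ and $Y=L^q(\nu)$. For a finite family of functions we abbreviate
\[
\|(f_i)\|_X:=\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_X .
\]
Implicit constants depend only on $n$, the exponents and the constants of the kernel. By the Marcinkiewicz--Zygmund theorem in the form due to Krivine \cite[Theorem 1.f.14]{LT}, a bounded linear operator $T$ between Banach lattices satisfies
\begin{equation}\label{MZ}
\|(Tf_i)\|\lesssim\|T\|\,\|(f_i)\|.
\end{equation}

A dyadic lattice is a family $\D=\bigcup_{k\in\Z}\D_k$, where $\D_k$ is a translate of the standard partition of $\R^n$ into half open cubes of side $2^{-k}$, and $\D_{k+1}$ refines $\D_k$. We write $l(Q)$ for the side length, $\ch(Q)$ for the set of children and $Q^{(j)}$ for the $j$th ancestor of $Q$, and we put
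\[
\rho(R,Q):=l(R)/l(Q).
\]
The $\mu$-average of $f$ over $Q$ is $\av f^\mu_Q$; it is zero if $\mu(Q)=0$. Let
\[
E^\mu_kf=\sum_{Q\in\D_k}\av f_Q^\mu1_Q,\qquad
\Delta^\mu_Qf=\sum_{I\in\ch(Q)}(\av f^\mu_I-\av f^\mu_Q)1_I,
\]
and let $M^\mu_sf=\sup_{Q\in\D}1_Q(\av{|f|^s}^\mu_Q)^{1/s}$ and $M^\mu=M^\mu_1$. We use the $\ell^2$-valued inequalities of Doob and Burkholder. The first is
\begin{equation}\label{FS}
\|(M^\mu_sf_i)\|_X\lesssim\|(f_i)\|_X,\qquad 1\le s<\min(p,2).
\end{equation}
The second says that, for functions supported in a cube $Q_0\in\D$,
\begin{equation}\label{Bu}
\|(S^\mu f_i)\|_X\simeq\|(f_i)\|_X,\qquad
S^\mu f:=\Big(|\av f^\mu_{Q_0}|^21_{Q_0}+\sum_{Q\subset Q_0}|\Delta_Q^\mu f|^2\Big)^{1/2}.
\end{equation}
For Lebesgue spaces see \cite[Chapters 3 and 4]{HNVW}. The Lorentz case follows by real interpolation and duality. The constants do not depend on the measure.

\subsection{Kernels and the quadratic Muckenhoupt condition}

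Fix $d>0$. A function $K$ on $\{(x,y):x\ne y\}$ with values in some $\R^N$ is a \emph{smooth kernel} if
\begin{equation}\label{kernel}
|\partial_x^\alpha K(x,y)|+|\partial_y^\alpha K(x,y)|\le C_\alpha|x-y|^{-d-|\alpha|}
\end{equation}
for all multi-indices $\alpha$. It is \emph{elliptic} if also $|K(x,y)|\ge c|x-y|^{-d}$. The Hilbert, Cauchy, Beurling and vector Riesz kernels are elliptic. In upper bounds we treat each component separately, so there $K$ is real valued.

Following \cite{V2}, let $\A$ be the best constant in
\begin{equation}\label{Apq}
\sum_ia_ib_i\frac{\mu(Q_i)\nu(R_i)}{l(Q_i)^d}\le\A\,\|(a_i1_{Q_i})\|_X\|(b_i1_{R_i})\|_{Y'},
\end{equation}
where $Q_i$ and $R_i$ are \emph{distinct} cubes with the same parent. Here and in all testing conditions the family is finite, the coefficients are non-negative, and the cubes belong to one lattice, which is arbitrary. Define
\[
A_If:=\frac{1_I}{l(I)^d}\int_{I^{(1)}\setminus I}f\ud\mu .
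\]
Pairing with $(g_i)$, and using \eqref{Apq} with averages of $|f_i|$ and $|g_i|$ as coefficients and then \eqref{FS}, we get
\begin{equation}\label{AI}
\|(A_{I_i}f_i)\|_Y\lesssim\A\,\|(f_i)\|_X,\qquad I_i\in\D.
\end{equation}
The necessity of \eqref{Apq} will come from the next lemma.

\begin{lemma}\label{separate}
Let $K$ be elliptic and let $Q,R\in\D$ have the same parent. Assume that $Q\ne R$, or that $\mu$ and $\nu$ have no common point mass. Then there are cubes $Q'\subset Q$ and $R'\subset R$ in $\D$, at a positive distance from each other, such that
\[
\frac{\mu(Q)\nu(R)}{l(Q)^d}\lesssim\int_{R'}\Big|\int_{Q'}K(x,y)\ud\mu(y)\Big|\ud\nu(x).
\]
\end{lemma}

\begin{proof}
We may assume $\mu(Q)\nu(R)>0$. Let $\mu_0$ and $\nu_0$ be the normalized restrictions of $\mu$ to $Q$ and of $\nu$ to $R$, and let $t_0=\operatorname{diam}Q^{(1)}$. Call $t\in(0,t_0]$ admissible if some closed ball of radius $t$ has mass at least $\frac12(1+(t/t_0)^{d/2})$ for both $\mu_0$ and $\nu_0$. Then $t_0$ is admissible. The admissible radii are bounded away from zero, since otherwise $\mu_0$ and $\nu_0$ would have a common atom by compactness. So there is an admissible $t$, with a ball $B$, such that $t/2$ is not admissible. Put $\tau=(t/t_0)^{d/2}$.

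Consider the dyadic cubes that meet $B$ and have side in $(\delta t/2,\delta t]$, where $\delta$ is a small constant. Call such a cube $\mu_0$-heavy if its $\mu_0$-mass is at least $c\tau$, and similarly for $\nu_0$. If $c=c(\delta,n,d)$ is small, the heavy cubes of either kind have total mass at least $\frac12(1+2^{-d/2}\tau)$. If every $\mu_0$-heavy cube were within distance $t/8$ of every $\nu_0$-heavy cube, all of them would lie in a ball of radius $t/2$, and $t/2$ would be admissible. Hence there are a $\mu_0$-heavy $Q'\subset Q$ and a $\nu_0$-heavy $R'\subset R$ with $t/8\le\dist(Q',R')\le2t$.

Fix $y_0\in Q'$. If $\delta$ is small, then $|K(x,y)-K(x,y_0)|\le\frac12|K(x,y_0)|$ on $R'\times Q'$. So the integral in the statement is at least a constant times $t^{-d}\tau^2\mu(Q)\nu(R)=t_0^{-d}\mu(Q)\nu(R)$.
\end{proof}

\subsection{Parameters and good cubes}

Fix $1<s<\min(p,p',q,q')$ and put
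\begin{equation}\label{parameters}
\lambda=\frac{d+n}{1-1/s},\qquad\beta=\lambda+n,\qquad\kappa=\lceil2\beta+d\rceil,\qquad\varepsilon=\frac1{4\beta}.
\end{equation}
Only the derivatives of order at most $\kappa$ in \eqref{kernel} will be used. Let $\Pol$ be the space of polynomials of degree less than $\kappa$. Fix an integer $r$ with $\sum_{j\ge r}2n(2^{-\varepsilon j}+2^{-j})\le\frac12$, and write $\hat J:=J^{(r)}$.

Given a top generation $k_1$, we call $J\in\D$ \emph{good} if
\[
\dist(J,\partial J^{(j)})\ge2^{-\varepsilon j}\,l(J^{(j)})\quad\text{whenever }j\ge r\text{ and }l(J^{(j)})\le2^{-k_1}.
\]
Write $\osc_J\varphi=\sup_J\varphi-\inf_J\varphi$. Since $\varepsilon(d+1)\le\frac12$, for such $J$ and $j$ we have
\begin{equation}\label{osc}
\osc_JK(\cdot,y)\lesssim2^{-j/2}\,l(J^{(j)})^{-d},\qquad y\notin J^{(j)}.
\end{equation}

\subsection{From square functions to weights}

The next lemma is a finite dimensional form of the factorization principle of \cite{RdF} and \cite[Section 2.3]{KLW}. Squares of vectors are taken coordinatewise.

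\begin{lemma}\label{weights}
Let $Z$ be $\R^N$ with a lattice norm. Let $\Gamma\subset Z\times Z$ be closed under multiplication by positive scalars, and assume that $\|(z_i')\|_Z\le\|(z_i)\|_Z$ for all finite families of pairs $(z_i,z_i')\in\Gamma$. Let $x,y\in Z$ be unit vectors, and suppose that no coordinate of $x$ vanishes. Then there is $w\in[0,\infty)^N$ such that
\[
w\cdot x^2=1,\qquad w\cdot y^2\ge\tfrac14,\qquad w\cdot z'^2\le4\,w\cdot z^2\quad\text{for all }(z,z')\in\Gamma.
\]
\end{lemma}

\begin{proof}
The finite sums $\sum_i(z_i'^2-4z_i^2)$ form a convex cone. It does not meet the open convex set of vectors that exceed $y^2-x^2/4$ in every coordinate. Otherwise $\sum z_i'^2+x^2/4>y^2+4\sum z_i^2$ in every coordinate, and with $t=\|(z_i)\|_Z$ this gives $t+\frac12>\max(1,2t)$, which is impossible. Hence some $w\ne0$ is non-positive on the cone and non-negative on the open set. The latter forces $w\ge0$ and $w\cdot y^2\ge\frac14w\cdot x^2>0$. It remains to normalize.
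\end{proof}

\section{A dyadic model operator}\label{model}

In this section we fix a cube $Q_0\in\D_{k_1}$ and an integer $m>k_1$. All cubes are dyadic subcubes of $Q_0$ of side at least $2^{-m}$, and those of side $2^{-m}$ are called \emph{cells}. Let $\J$ be a family of good cubes $J$ with $l(J)>2^{-m}$ and $\hat J\subset Q_0$. For a function $f$ that is constant on cells put
\[
\delta_I=\av f_I^\mu-\av f^\mu_{I^{(1)}}\quad(I\ne Q_0),\qquad\delta_{Q_0}=\av f_{Q_0}^\mu .
\]

Let $v,u\ge0$ be constant on cells. We write $v(E)=\int_Ev\ud\mu$ and $u(E)=\int_Eu\ud\nu$, and we denote the norms of $L^2(v\ud\mu)$ and $L^2(u\ud\nu)$ on $Q_0$ by $\|\cdot\|_v$ and $\|\cdot\|_u$. We assume that
\begin{equation}\label{W}
\begin{gathered}
\|M_s^\mu\varphi\|_v\lesssim\|\varphi\|_v,\qquad\|S^\mu\varphi\|_v\simeq\|\varphi\|_v,\\
\|M^\nu\varphi\|_u\lesssim\|\varphi\|_u,\qquad\|A_I\varphi\|_u\lesssim\|\varphi\|_v\quad(I\subsetneq Q_0)
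\end{gathered}
\end{equation}
for all $\varphi$ on $Q_0$ that are constant on cells. Lemma \ref{weights} will provide such weights.

To allow common point masses we delete the heaviest cell, in the spirit of the punctured Muckenhoupt conditions of \cite{SSU}. Put
\[
u^\circ(Q)=\min_{\text{cells }z}u(Q\setminus z),\qquad\theta_Q=\frac{\mu(Q)}{l(Q)^d},\qquad\alpha_Q=\theta_Q\,u^\circ(Q)^{1/2}.
\]
Note that $\sum_Ju^\circ(J)\le u^\circ(Q)$ for disjoint cubes $J\subset Q$.

\begin{lemma}
For every cube $Q$, every $J\in\J$ and every bounded continuous $\varphi$ on $J$,
\begin{equation}\label{punct}
\|\Delta^\nu_J\varphi\|_u\lesssim u^\circ(J)^{1/2}\osc_J\varphi,\qquad\alpha_Q\lesssim v(Q)^{1/2}.
\end{equation}
If $Q\subset R$ and $\mu(R)>0$, then
\begin{equation}\label{gain}
\Big(\frac{\mu(Q)}{\mu(R)}\Big)^{2/s}v(R)\lesssim v(Q),\qquad
\alpha_Q\lesssim\rho(Q,R)^{-d}\Big(\frac{\mu(Q)}{\mu(R)}\Big)^{1-1/s}v(Q)^{1/2}.
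\end{equation}
\end{lemma}

\begin{proof}
Let $J_0$ be the child of $J$ that contains a cell of largest $u$-mass in $J$. Subtracting from $\varphi$ its $\nu$-average on $J_0$ (or any of its values, if $\nu(J_0)=0$), we see that $|\Delta_J^\nu\varphi|\le2(\osc_J\varphi)M^\nu1_{J\setminus J_0}$. The first estimate in \eqref{punct} follows from \eqref{W}.

For the second, assume $\mu(Q)>0$. By \eqref{W},
\begin{equation}\label{offset}
\mu(I^{(1)}\setminus I)\,u(I)^{1/2}\lesssim l(I)^dv(Q)^{1/2},\qquad I\subsetneq Q.
\end{equation}
The subcubes of $Q$ with mass larger than $\mu(Q)/2$ form a chain; let $B$ be the smallest. The set $Q\setminus B$ is a union of cubes $I$ with $B\subset I^{(1)}\setminus I$, at most $2^n$ in each generation. Summing the squares of \eqref{offset} gives $\mu(Q)^2u(Q\setminus B)\lesssim l(Q)^{2d}v(Q)$. If $B$ is a cell, we are done. Otherwise each $I\in\ch(B)$ has $\mu(Q\setminus I)\ge\mu(Q)/2$. Summing \eqref{offset} over the cubes between $I$ and $Q$ gives $\mu(Q\setminus I)u(I)^{1/2}\lesssim l(Q)^dv(Q)^{1/2}$, which takes care of $u(B)$.

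The first estimate in \eqref{gain} is the bound for $M_s^\mu1_Q$. The second follows from it, from $\alpha_Q\le\rho(Q,R)^{-d}\frac{\mu(Q)}{\mu(R)}\alpha_R$ and from $\alpha_R\lesssim v(R)^{1/2}$.
\end{proof}

A \emph{tree} is a family $\Tr$ of cubes that has a largest element $R_0$, the root, and contains the parent and the siblings of each of its other members. Its minimal elements are \emph{leaves}, and the others are \emph{inner} cubes. Put
\[
[f]_\Tr^2=\sum_{I\in\Tr\setminus\{R_0\}}\delta_I^2\,v(I).
\]
We use the Carleson embedding theorem in the following form. If $c_I\ge0$ and $\sum_{I\in\Tr,\,I\subset Q}c_I\lesssim v(Q)$ for all $Q\in\Tr$, then
\begin{equation}\label{Carleson}
\sum_{I\in\Tr}c_I\,|\av f^\mu_I-\av f^\mu_{R_0}|^2\lesssim[f]_\Tr^2 .
\end{equation}
Indeed, the differences on the left are the averages of $\varphi=\sum_{I\in\Tr\setminus\{R_0\}}\delta_I1_I$. By considering level sets, the left side is $\lesssim\|M^\mu\varphi\|_v^2$, and \eqref{W} applies.

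For a cube $Q$ define a function on the interiors of its children by
\[
p_Q(x)=\int_{Q\setminus I}K(x,y)\ud\mu(y),\qquad x\in\operatorname{int}I,\quad I\in\ch(Q).
\]
By \eqref{osc},
\begin{equation}\label{oscp}
\osc_Jp_Q\lesssim\rho(J,Q)^{1/2}\theta_Q,\qquad J\in\J,\quad\hat J\subsetneq Q.
\end{equation}
Let $H=\bigoplus_{J\in\J}H_J$ be an orthogonal sum of Hilbert spaces. For $\xi\in H$, let $\xi|_R$ be the vector obtained by keeping only the coordinates $J$ with $\hat J\subset R$. Let $H(R)$ be the space of all such vectors.

\begin{definition}\label{system}
A \emph{system} on a tree $\Tr$ with root $R_0$ consists of linear maps $L_J:C(\overline J)\to H_J$, for $J\in\J$ with $\hat J\subset R_0$, and of vectors $U_Q\in H(Q)$, for $Q\in\Tr$, such that
\begin{gather}
\|L_J\varphi\|\le u^\circ(J)^{1/2}\osc_J\varphi,\qquad\|U_Q\|^2\le v(Q),\label{sys1}\\
U_Q|_I=U_I+L^Ip_Q\quad\text{for inner cubes $Q$ and $I\in\ch(Q)$}.\label{sys2}
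\end{gather}
Here $L^R\varphi:=(L_J\varphi)_{\hat J\subset R}\in H(R)$. The \emph{rank} of the system is $\dim L^{R_0}\Pol$.
\end{definition}

In the application $L_J=\Delta_J^\nu$, and $U_Q$ consists of the martingale differences of $T^\mu1_Q$. The more general notion is needed for the induction.

\begin{theorem}\label{core}
Every system satisfies
\[
\Big\|\sum_{I\in\Tr\setminus\{R_0\}}\delta_IU_I\Big\|\lesssim[f]_\Tr .
\]
\end{theorem}

\begin{proof}
All cubes named $F,I,Q,R$ below belong to $\Tr$. Let $\Pi_R$ be the orthogonal projection of $H$ onto $L^R\Pol$, and let $\Lambda_R$ be the one onto $H(R)\ominus L^R\Pol$. The range of $\Lambda_R$ increases with $R$, and the ranges for disjoint cubes are orthogonal. Hence
\[
D_R:=\Lambda_R-\sum_{I\in\ch(R)}\Lambda_I\quad(R\text{ inner}),\qquad D_R:=\Lambda_R\quad(R\text{ a leaf})
\]
are mutually orthogonal projections, and $\Lambda_I=\sum_{R\subset I}D_R$. We split $U_I=\Lambda_IU_I+\Pi_IU_I$.

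\subsection*{Approximation by polynomials}
We claim that
\begin{equation}\label{approx}
\|\Lambda_RL^Rp_Q\|\lesssim\rho(R,Q)^\beta\alpha_Q,\qquad R\subsetneq Q.
\end{equation}
Let $Q=R^{(k)}$ and let $I$ be the child of $Q$ that contains $R$. Suppose first that $\dist(R,\partial I)\ge2^{-k/2}l(Q)$. By \eqref{kernel}, the Taylor polynomial $P\in\Pol$ of $p_Q$ at the centre of $R$ satisfies
\[
l(R)\,|\nabla(p_Q-P)|\lesssim2^{-k(\kappa-d)/2}\theta_Q\le2^{-\beta k}\theta_Q\quad\text{on }R.
\]
Thus
\[
\|L^R(p_Q-P)\|^2\lesssim2^{-2\beta k}\theta_Q^2\sum_{J\subset R}\rho(J,R)^2u^\circ(J)\lesssim2^{-2\beta k}\alpha_Q^2.
\]
In the opposite case every $J\in\J$ with $\hat J\subset R$ has $\dist(J,\partial I)\lesssim2^{-k/2}l(Q)$. If $Q=J^{(j)}$, goodness forces $j\ge k/(2\varepsilon)-C=2\beta k-C$. By \eqref{oscp},
\[
\|L^Rp_Q\|^2\lesssim\sum_{j\ge2\beta k-C}2^{-j}\alpha_Q^2\lesssim2^{-2\beta k}\alpha_Q^2.
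\]
This proves \eqref{approx}.

\subsection*{Estimation of the part orthogonal to polynomials}
We show that, whatever the rank,
\begin{equation}\label{Lambda}
\Big\|\sum_{I\ne R_0}\delta_I\Lambda_IU_I\Big\|^2
=\sum_R\Big\|D_R\sum_{R\subset I\subsetneq R_0}\delta_IU_I\Big\|^2\lesssim[f]_\Tr^2 .
\end{equation}
Call $F$ a \emph{record} if $\mu(F)l(F)^{-\lambda}>\mu(Q)l(Q)^{-\lambda}$ for all $Q\supsetneq F$. The root is a record. Let $Q^*$ be the smallest record that contains $Q$, so that $\mu(Q)\le\rho(Q,Q^*)^\lambda\mu(Q^*)$. By \eqref{gain} and the choice of $\lambda$,
\begin{equation}\label{dip}
\alpha_Q\lesssim\rho(Q,Q^*)^nv(Q)^{1/2}\quad\text{for all }Q.
\end{equation}
By \eqref{punct} and \eqref{gain} we also have
\begin{equation}\label{record}
\alpha_Q\lesssim v(Q)^{1/2}\lesssim\rho(F,Q)^{-\lambda}v(F)^{1/2}\quad\text{if $F\subset Q$ is a record}.
\end{equation}

Write $f_Q=\av f^\mu_Q-\av f^\mu_{R_0}$. Iteration of \eqref{sys2} gives
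\begin{equation}\label{tele}
U_I|_R=U_R+\sum_{R\subsetneq Q\subset I}L^Rp_Q,\qquad R\subset I.
\end{equation}
Therefore
\begin{align*}
\sum_{R\subset I\subsetneq R_0}\delta_IU_I|_R
&=f_RU_R+\sum_{Q\supsetneq R}f_QL^Rp_Q\\
&=f_{R^*}U_{R_0}|_R+(f_R-f_{R^*})U_R+\sum_{Q\supsetneq R}(f_Q-f_{R^*})L^Rp_Q .
\end{align*}
We apply $D_R$ to the three terms and sum the squares of the norms over $R$.

\emph{First term.} If $F$ is a record, then \eqref{tele}, \eqref{approx} and \eqref{record} give
\[
\sum_{R\subset F}\|D_RU_{R_0}\|^2=\|\Lambda_FU_{R_0}\|^2
\lesssim\Big(\|U_F\|+\sum_{Q\supsetneq F}\rho(F,Q)^\beta\alpha_Q\Big)^2\lesssim v(F).
\]
So \eqref{Carleson} applies with $c_F=\sum_{R:R^*=F}\|D_RU_{R_0}\|^2$ for records, and with $c_I=0$ for the other cubes. This gives the bound $[f]_\Tr^2$.

\emph{Second term.} Let $R\subset I$ and $R^*=I^*=F$. By \eqref{tele}, \eqref{approx} and \eqref{dip},
\[
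\|D_RU_R-D_RU_I\|\lesssim\sum_{R\subsetneq Q\subset I}\rho(R,Q)^\beta\rho(Q,I)^nv(I)^{1/2}\lesssim\rho(R,I)^nv(I)^{1/2}.
\]
Since $\sum_{R\subset I}\rho(R,I)^{2n}\le2$, we get $\sum_{R\subset I,\,R^*=F}\|D_RU_R\|^2\lesssim v(I)$. Let $\Tr_F$ be the tree formed by the cubes $Q$ with $Q^*=F$ and their children in $\Tr$. Then \eqref{Carleson} on $\Tr_F$ gives
\[
\sum_{R:R^*=F}|f_R-f_F|^2\|D_RU_R\|^2\lesssim[f]_{\Tr_F}^2,
\]
and $\sum_F[f]^2_{\Tr_F}=[f]_\Tr^2$.

\emph{Third term.} Let $F=R^*$ and $b_I=|\delta_I|v(I)^{1/2}$. By \eqref{dip} and \eqref{record}, respectively,
\[
|f_Q-f_F|\,\alpha_Q\lesssim
\begin{cases}
\sum_{Q\subset I\subsetneq F}\rho(Q,I)^nb_I,&R\subsetneq Q\subset F,\\
\rho(R,Q)^{-\lambda}\sum_{F\subset I\subsetneq Q}b_I,&Q\supsetneq F.
\end{cases}
\]
Multiply by $\rho(R,Q)^\beta$ and sum over $Q$. By \eqref{approx} and $\beta=\lambda+n$,
\[
\Big\|D_R\sum_{Q\supsetneq R}(f_Q-f_F)L^Rp_Q\Big\|\lesssim\sum_{R\subset I\subsetneq R_0}\rho(R,I)^nb_I .
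\]
For fixed $k$, the terms with $I=R^{(k)}$ have $\ell^2$ norm in $R$ at most $2^{-nk/2}[f]_\Tr$. Summation over $k$ completes the proof of \eqref{Lambda}.

\subsection*{Removal of one polynomial}
We now use induction on the rank. The rank is at most $\dim\Pol$, so the constants are allowed to depend on it. If the rank is zero, all $\Pi_I$ vanish and \eqref{Lambda} is the assertion. Assume that the theorem holds for all systems of smaller rank than the given one.

\emph{Claim.} Let $R$ be an inner cube of $\Tr$ and let $P\in\Pol$. There is a tree $\Tr(R)\subset\Tr$ that has $R$ as its root and as an inner cube, and satisfies
\begin{equation}\label{claim}
\Big\|\sum_{I\in\Tr(R)\setminus\{R\}}\delta_IU_I\Big\|\lesssim[f]_{\Tr(R)},\qquad
\sum_{R'\in\operatorname{st}(R)}\|L^{R'}P\|^2\le\frac14\|L^RP\|^2 .
\end{equation}
Here $\operatorname{st}(R)$ is the set of leaves of $\Tr(R)$ that are inner cubes of $\Tr$.

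If $L^RP=0$, take $\Tr(R)=\{R\}\cup\ch(R)$ and use \eqref{sys1}. So let $L^RP\ne0$. Put $\Pol_0=\{Z\in\Pol:L^RZ=0\}$, and for any subcube $B$ of $R$ define the seminorm
\[
|\varphi|_B=\inf_{Z\in\Pol_0}\osc_B(\varphi-Z).
\]
Since $\Pol_0$ contains the constants and $P\notin\Pol_0$, we have $|P|_B>0$. For $J\in\J$ with $\hat J\subset Q\subset R$,
\begin{equation}\label{scaling}
\|L_J\varphi\|\le u^\circ(J)^{1/2}|\varphi|_J,\qquad
\rho(J,Q)^\kappa|P|_Q\lesssim|P|_J\lesssim\rho(J,Q)|P|_Q .
\end{equation}
The last two inequalities hold for the oscillation of every polynomial in $\Pol$, and therefore also for the infimum. Define
\[
h(Q)=\|L^QP\|^2=\sum_{j\ge r}h_j(Q),\qquad h_j(Q)=\sum_{J:J^{(j)}=Q}\|L_JP\|^2,
\]
and
\[
e(Q)=\frac{h(Q)}{u^\circ(Q)|P|_Q^2},\qquad\gamma=\frac1{4\kappa}.
\]
If $u^\circ(Q)=0$, then $h(Q)=0$ and we set $e(Q)=0$. By \eqref{scaling} we have $\sum_j2^jh_j(Q)\lesssim u^\circ(Q)|P|_Q^2$, and in particular $e(Q)\lesssim1$. H\"older's inequality gives
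\[
h(Q)^{1+\gamma}\le\Big(\sum_j2^jh_j(Q)\Big)^\gamma\sum_j2^{-\gamma j}h_j(Q),
\]
and so $e(Q)^\gamma h(Q)\lesssim\sum_j2^{-\gamma j}h_j(Q)$. Since $\sum_{Q\subset R}h_j(Q)\le h(R)$ for each $j$, we obtain
\begin{equation}\label{hazard}
\sum_{Q\subset R}e(Q)^\gamma h(Q)\le C_0h(R)
\end{equation}
with a constant $C_0\lesssim1$.

The stopping cubes are the maximal $R'\subsetneq R$ in $\Tr$ with $\sum_{R'\subsetneq Q\subset R}e(Q)^\gamma>4C_0$. Let $\Tr(R)$ consist of the cubes of $\Tr$ in $R$ that are not strictly contained in a stopping cube. As $h$ is superadditive,
\[
4C_0\sum_{R'}h(R')\le\sum_{Q\subset R}e(Q)^\gamma\sum_{R'\subsetneq Q}h(R')\le C_0h(R),
\]
which gives the second estimate in \eqref{claim}. Below, $\sum'$ denotes a sum over the inner cubes of $\Tr(R)$. By construction $\sum'_Qe(Q)^\gamma1_Q\lesssim1$, and hence
\begin{equation}\label{eCarl}
\sideset{}{'}\sum_{Q\subset I}e(Q)^\gamma v(Q)\lesssim v(I),\qquad I\in\Tr(R).
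\end{equation}

By the Hahn--Banach theorem there are linear functionals $c_J$ on $C(\overline J)$ with $c_J(P)=1$ and $|c_J(\varphi)|\le|\varphi|_J/|P|_J$. For $\hat J\subset R$ and $Q,I\in\Tr(R)$ put
\[
\tilde L_J\varphi=L_J\varphi-c_J(\varphi)L_JP,\qquad
w_Q=\big(c_J(p_Q)L_JP\big)_{\hat J\subsetneq Q},\qquad
\tilde U_I=U_I-\sideset{}{'}\sum_{Q\subset I}w_Q .
\]
Let $w_{Q,j}$ be the part of $w_Q$ with $J^{(j)}=Q$. By \eqref{oscp}, \eqref{scaling} and \eqref{punct},
\begin{align*}
\|w_{Q,j}\|^2&\lesssim2^{-j}\theta_Q^2\sum_{J:J^{(j)}=Q}\frac{\|L_JP\|^2}{|P|_J^2}
\lesssim2^{-j}\alpha_Q^2\min\big(1,4^{\kappa j}e(Q)\big)\\
&\lesssim2^{-j/2}e(Q)^\gamma v(Q).
\end{align*}
For fixed $j$ the vectors $w_{Q,j}$ are mutually orthogonal. Thus, for any numbers $t_Q$,
\begin{equation}\label{Bessel}
\Big\|\sideset{}{'}\sum_Qt_Qw_Q\Big\|^2\lesssim\sideset{}{'}\sum_Qt_Q^2\,e(Q)^\gamma v(Q).
\end{equation}

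We check that $(\tilde L_J,\tilde U_I)$ is a constant multiple of a system on $\Tr(R)$. First, $\|\tilde L_J\varphi\|\le2u^\circ(J)^{1/2}\osc_J\varphi$ by \eqref{scaling}. Next, $\|\tilde U_I\|^2\lesssim v(I)$ by \eqref{Bessel} and \eqref{eCarl}. Finally, if $Q$ is an inner cube of $\Tr(R)$ and $I\in\ch(Q)$, then
\[
\tilde U_Q|_I-\tilde U_I=L^Ip_Q-w_Q|_I=\tilde L^Ip_Q.
\]
Every $\tilde L_J$ annihilates both $\Pol_0$ and $P$. So the new rank is less than $\dim L^R\Pol\le\dim L^{R_0}\Pol$, and the induction hypothesis gives $\|\sum_I\delta_I\tilde U_I\|\lesssim[f]_{\Tr(R)}$, where $I$ runs over $\Tr(R)\setminus\{R\}$. The difference
\[
\sum_I\delta_I(U_I-\tilde U_I)=\sideset{}{'}\sum_Q\big(\av f^\mu_Q-\av f^\mu_R\big)w_Q
\]
has the same bound, by \eqref{Bessel}, \eqref{eCarl} and \eqref{Carleson}. The Claim is proved.

\subsection*{Estimation of the polynomial part}
We may assume that $R_0$ is an inner cube. Fix a unit vector $\xi\in H$. Apply the Claim to $R=R_0$ and to a polynomial with $L^RP=\Pi_R\xi$. Do the same for each cube of $\operatorname{st}(R_0)$, and continue. This produces a finite family $\mathscr R$ of roots, and each inner cube of $\Tr$ is an inner cube of exactly one $\Tr(R)$, $R\in\mathscr R$.

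Let $\xi_R$ be the sum of $D_Q\xi$ over the inner cubes $Q$ of $\Tr(R)$. Then $\sum_{R\in\mathscr R}\|\xi_R\|^2\le1$. The vector $\xi|_R-\Pi_R\xi-\xi_R$ is the sum of $\Lambda_Q\xi$ over the leaves $Q$ of $\Tr(R)$. Such a leaf is contained in, or disjoint from, any given $I\in\Tr(R)$, and in both cases $\Pi_I\Lambda_Q=0$. Hence
\begin{equation}\label{local}
\Pi_I\xi=\Pi_I(\Pi_R\xi+\xi_R),\qquad I\in\Tr(R).
\end{equation}
In particular, $\Pi_{R'}\xi=L^{R'}P+\Pi_{R'}\xi_R$ for $R'\in\operatorname{st}(R)$. By \eqref{claim},
\[
\sum_{R'\in\operatorname{st}(R)}\|\Pi_{R'}\xi\|^2\le\tfrac12\|\Pi_R\xi\|^2+2\|\xi_R\|^2 .
\]
Summing over $R\in\mathscr R$ and absorbing, we get $\sum_{R\in\mathscr R}\|\Pi_R\xi\|^2\le6$.

The first estimate in \eqref{claim}, together with \eqref{Lambda} for the restriction of the system to $\Tr(R)$, gives $\|\sum_{I\in\Tr(R)\setminus\{R\}}\delta_I\Pi_IU_I\|\lesssim[f]_{\Tr(R)}$. So \eqref{local} and the Cauchy--Schwarz inequality yield
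\[
\Big|\Big\langle\sum_{I\ne R_0}\delta_I\Pi_IU_I,\xi\Big\rangle\Big|
\lesssim\sum_{R\in\mathscr R}[f]_{\Tr(R)}\|\Pi_R\xi+\xi_R\|\lesssim[f]_\Tr .
\]
Together with \eqref{Lambda}, this completes the induction.
\end{proof}

\section{Singular integrals}\label{SI}

A \emph{step function} is a finite linear combination of indicators of bounded boxes $\prod_j[a_j,b_j)$. We write $\av{f,g}_\nu=\int fg\ud\nu$.

\begin{definition}
A \emph{singular integral} with a smooth kernel $K$ is a pair of linear maps $T^\mu$ and $T^\nu$, from step functions into $L^1_{\rm loc}(\nu)$ and $L^1_{\rm loc}(\mu)$ respectively, such that $\av{T^\mu f,g}_\nu=\av{f,T^\nu g}_\mu$ and
\[
T^\mu f(x)=\int K(x,y)f(y)\ud\mu(y)\quad\text{for $\nu$-a.e. }x\notin\operatorname{supp}f.
\]
We denote by $\|T^\mu\|$ the best constant in $\|T^\mu f\|_Y\le C\|f\|_X$ for step functions $f$.
\end{definition}

By Fubini's theorem, $T^\nu$ is represented in the same way by the transposed kernel. The smooth truncations of a smooth kernel satisfy \eqref{kernel} uniformly, so the results below also apply uniformly to truncated operators.

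The local and global square function testing constants $\T$ and $\T_{\rm gl}$ are the best constants in
\[
\|(a_i1_{Q_i}T^\mu1_{Q_i})\|_Y\le\T\|(a_i1_{Q_i})\|_X,\qquad
\|(a_iT^\mu1_{Q_i})\|_Y\le\T_{\rm gl}\|(a_i1_{Q_i})\|_X .
\]
The dual constants $\T^*$ and $\T^*_{\rm gl}$ are defined with $(T^\nu,Y',X')$ in place of $(T^\mu,X,Y)$. The weak boundedness constant $\W$ is the best constant in
\[
\sum_ia_ib_i|\av{T^\mu1_{Q_i},1_{R_i}}_\nu|\le\W\,\|(a_i1_{Q_i})\|_X\|(b_i1_{R_i})\|_{Y'},
\]
where $l(Q_i)=l(R_i)$ and $\overline{Q_i}\cap\overline{R_i}\ne\emptyset$.

\begin{theorem}\label{main}
Let $\mu,\nu$ be Radon measures on $\R^n$, and let $X=L^{p,p_1}(\mu)$ and $Y=L^{q,q_1}(\nu)$, where $1<p,q<\infty$ and $1\le p_1,q_1\le\infty$. Every singular integral with a smooth kernel satisfies
\begin{equation}\label{sufficient}
\|T^\mu\|\lesssim\T+\T^*+\W+\A .
\end{equation}
If the kernel is elliptic, then
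\[
\|T^\mu\|\simeq\T_{\rm gl}+\T^*_{\rm gl}\simeq\T+\T^*+\W+\A .
\]
The implicit constants do not depend on the measures.
\end{theorem}

\begin{remark}
For Lebesgue spaces with $p\le2\le q$, Minkowski's inequality shows that it is enough to have one term in each condition. For $p=q\ne2$ such scalar conditions are not sufficient, already for the Hilbert transform \cite{ALSU}. The proof uses $\kappa$ derivatives of the kernel, and we have not tried to minimize this number. We make no claim about kernels that are only H\"older continuous.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{MZ} and duality,
\[
\T+\T^*+\W\lesssim\T_{\rm gl}+\T_{\rm gl}^*\lesssim\|T^\mu\|.
\]
If $K$ is elliptic, Lemma \ref{separate} bounds the left side of \eqref{Apq} by a constant times
\[
\sum_ia_ib_i\int_{R_i}|T^\mu1_{Q_i'}|\ud\nu\lesssim\T_{\rm gl}\|(a_i1_{Q_i})\|_X\|(b_i1_{R_i})\|_{Y'}.
\]
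Hence $\A\lesssim\T_{\rm gl}$, and it remains to prove \eqref{sufficient}.

Let $\mathcal N$ be a finite number larger than $\T+\T^*+\W+\A$. We show that $|\av{T^\mu f,g}_\nu|\lesssim\mathcal N$ for step functions with $\|f\|_X=\|g\|_{Y'}=1$. We may assume that $f$ and $g$ are constant on the standard dyadic cubes of some side $2^{-m}$. Indeed, every step function is a bounded pointwise limit, and a norm limit, of such functions supported in a fixed cube. Since both $T^\mu$ and $T^\nu$ take values in $L^1_{\rm loc}$, we can pass to the limit in one variable at a time. Choose $k_0<m$ so that $f$ and $g$ vanish outside a half open cube $\Omega$ of side $2^{-k_0}$.

\subsection*{Reduction to good cubes}
Choose $k_1\le k_0-r$ with $2^{-m\varepsilon}2^{-k_1(1-\varepsilon)}>\operatorname{diam}\Omega$. Let $\D$ be the standard lattice translated by a random vector $\omega$, uniformly distributed in $2^{-m}\Z^n\cap[0,2^{-k_1})^n$. We have $f=E_m^\mu f$ and $g=E^\nu_mg$ almost everywhere, and telescoping gives
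\begin{multline*}
\av{T^\mu f,g}_\nu=\av{T^\mu E^\mu_{k_0}f,E^\nu_{k_0}g}_\nu\\
+\sum_{k=k_0}^{m-1}\sum_{J\in\D_k}\Big(\av{T^\mu E^\mu_{k+1}f,\Delta_J^\nu g}_\nu+\av{\Delta^\mu_Jf,T^\nu E^\nu_kg}_\mu\Big).
\end{multline*}
The first term involves at most $2^n$ cubes, which touch each other, so it is $\lesssim\W$.

The generations $\D_k$ and $\D_{k+1}$, and thus all the terms with a given $k$, depend only on $\omega$ modulo $2^{-k}\Z^n$. Conditionally on this residue, the position of a cube $J\in\D_k$ inside its ancestor in $\D_{k_1}$ is uniformly distributed. So the conditional probability that $J$ is good is a number $\pi_k$ depending only on $k$, and $\pi_k\ge\frac12$ by the choice of $r$. After taking expectations we may therefore keep only the good cubes $J$, with the factors $1/\pi_k\le2$.

Now fix $\D$. Let $\J$ be the family of good cubes that meet $\Omega$ and belong to the generations $k_0\le k<m$. We may assume that $\J\ne\emptyset$. By the choice of $k_1$, one cube $Q_0\in\D_{k_1}$ contains $\Omega$ and all $\hat J$ with $J\in\J$. The hypotheses are symmetric under the exchange of $(T^\mu,X,Y)$ and $(T^\nu,Y',X')$. So it suffices to prove, for $i\in\{0,1\}$, that
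\begin{equation}\label{half}
\sum_{k}\sum_{J\in\J\cap\D_k}|\av{T^\mu E^\mu_{k+i}f,\Delta_J^\nu g}_\nu|\lesssim\mathcal N .
\end{equation}

For $Q\subset Q_0$, let $\Delta_Q^jf$ be the sum of $\Delta^\mu_Rf$ over $R\subset Q$ with $l(R)>2^{-j}l(Q)$. By \eqref{Bu},
\begin{equation}\label{blocks}
\|(\Delta_Q^jf)_Q\|_X\lesssim j .
\end{equation}
For $J\in\J\cap\D_k$ we have, with $\delta_I$ as in Section \ref{model},
\[
E^\mu_{k+i}f=\Delta_{\hat J}^{r+i}f
+\sum_{\substack{j>r\\J^{(j)}\subset Q_0}}1_{J^{(j)}\setminus J^{(j-1)}}\Delta^{j+i}_{J^{(j)}}f
+\sum_{\hat J\subset I\subset Q_0}\delta_I1_I .
\]
Indeed, the last sum equals $\av f^\mu_{\hat J}$ on $\hat J$ and $\av f^\mu_{J^{(j)}}$ on $J^{(j)}\setminus J^{(j-1)}$. Denote the three corresponding parts of \eqref{half} by $\mathrm{I}$, $\mathrm{II}$ and $\mathrm{III}$.

\subsection*{Estimation of $\mathrm{I}$}
Expand $\Delta_{\hat J}^{r+i}f$ and $\Delta^\nu_Jg$ into indicators of cubes $Q,R\subset\hat J$ of side $l(J)/2$. There are boundedly many terms for each $\hat J$. To the touching pairs we apply the weak boundedness property. For the other pairs, \eqref{kernel} gives $|\av{T^\mu1_Q,1_R}_\nu|\lesssim\av{A_I1_Q,1_R}_\nu$, where $I$ is the largest dyadic cube that contains $R$ but not $Q$, and we apply \eqref{AI}. Altogether,
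\[
\mathrm I\lesssim(\W+\A)\,\|(\Delta_Q^{r+i}f)_Q\|_X\|(\Delta_J^\nu g)_J\|_{Y'}\lesssim\mathcal N .
\]

\subsection*{Estimation of $\mathrm{II}$}
Fix $j>r$ and write $I=J^{(j-1)}$. Since $\Delta_J^\nu g$ has mean zero, \eqref{osc} bounds the term of $J$ by a constant times
\[
2^{-j/2}\int A_I\big(|\Delta_{I^{(1)}}^{j+i}f|\big)\,|\Delta_J^\nu g|\ud\nu .
\]
The cubes $J$ with the same $I$ are disjoint. Use the Cauchy--Schwarz inequality in $I$, and then \eqref{AI}, \eqref{blocks} and \eqref{Bu}. The sum over $J$ is $\lesssim j2^{-j/2}\A$, and so $\mathrm{II}\lesssim\mathcal N$.

\subsection*{Estimation of $\mathrm{III}$}
By \eqref{Bu}, $\mathrm{III}\lesssim\|G\|_Y$, where
\[
G=\Big(\sum_{J\in\J}\Big|\sum_{\hat J\subset I\subset Q_0}\delta_I\Delta^\nu_JT^\mu1_I\Big|^2\Big)^{1/2}.
\]
We may assume that $\|G\|_Y>0$. Put
\[
\psi_I=\Big(\sum_{J\in\J:\,\hat J\subset I}|\Delta_J^\nu T^\mu1_I|^2\Big)^{1/2}\le S^\nu(1_IT^\mu1_I).
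\]
By \eqref{Bu} and the local testing condition,
\begin{equation}\label{psi}
\|(a_I\psi_I)\|_Y\lesssim\T\|(a_I1_I)\|_X .
\end{equation}

Let $X_0$ and $Y_0$ be the spaces of functions on $Q_0$ that are constant on cells, taken modulo null sets and with the norms of $X$ and $Y$. Let $Z=X_0\oplus Y_0$ with the sum norm. Consider the following pairs of elements of $Z$, and their positive multiples:
\begin{align*}
&(\varphi,M_s^\mu\varphi),\quad(\varphi,S^\mu\varphi),\quad(S^\mu\varphi,\varphi)&&\text{in }X_0\times X_0,\\
&(\varphi,M^\nu\varphi)&&\text{in }Y_0\times Y_0,\\
&(\varphi,A_I\varphi/\mathcal N),\quad(1_I,\psi_I/\mathcal N)&&\text{in }X_0\times Y_0 .
\end{align*}
By \eqref{FS}, \eqref{Bu}, \eqref{AI} and \eqref{psi}, they satisfy the hypothesis of Lemma \ref{weights} once the second entries are multiplied by a small constant. We apply the lemma with $x$ and $y$ the normalizations of $(|f|+\tau)\oplus\tau$ and $0\oplus G$, where $\tau>0$ is small. Write the resulting weight on a cell $z$ as $v(z)$ in $X_0$ and as $\mathcal N^2u(z)$ in $Y_0$. Then $v$ and $u$ satisfy \eqref{W}, and
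\[
\|\psi_I\|_u^2\lesssim v(I),\qquad\|f\|_v\lesssim1,\qquad\|G\|_Y\lesssim\mathcal N\|G\|_u .
\]

Let $\Tr$ be the tree of all subcubes of $Q_0$ of side at least $2^{-m}$. Set
\[
H_J=L^2(J,u\ud\nu),\qquad L_J=\Delta_J^\nu,\qquad U_I=(\Delta^\nu_JT^\mu1_I)_{\hat J\subset I}.
\]
Then \eqref{sys1} holds up to constants, by \eqref{punct} and because $\|U_I\|=\|\psi_I\|_u$. The identity \eqref{sys2} holds because $T^\mu1_{Q\setminus I}=p_Q$ almost everywhere in the interior of $I\in\ch(Q)$. So Theorem \ref{core} gives
\[
\|G\|_u=\Big\|\sum_{I\in\Tr}\delta_IU_I\Big\|\lesssim|\delta_{Q_0}|v(Q_0)^{1/2}+[f]_\Tr\lesssim\|S^\mu f\|_v\lesssim1 .
\]
Thus $\mathrm{III}\lesssim\mathcal N$. This proves \eqref{half} and the theorem.
\end{proof}

\section{Maximal truncations}\label{maximal}

In this section $X=L^p(\mu)$ and $Y=L^q(\nu)$. Fix a smooth function $\eta$ with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty]$. Let $T_t^\mu$ and $T^\nu_t$ be the integral operators given by the kernel $K(x,y)\eta(|x-y|/t)$ and its transpose, and put
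\[
T_\sharp f=\sup_{t>0}|T_t^\mu f|.
\]
Lacey, Sawyer and Uriarte-Tuero \cite{LSU} characterized two weight inequalities for maximal truncations when $\mu$ is doubling. They test on all subsets of cubes, and their dual condition involves the maximal truncation itself. For smooth truncations Theorem \ref{main} gives a characterization without these features.

\begin{theorem}
Let $1<p,q<\infty$, let $K$ be smooth and elliptic, and let $\mu,\nu$ be Radon measures without common point masses. Let $\T_\sharp$ be the best constant for which both of the inequalities
\begin{align*}
\Big\|\sup_{t>0}\Big(\sum_i|a_iT^\mu_t1_{Q_i}|^2\Big)^{1/2}\Big\|_{L^q(\nu)}&\le\T_\sharp\|(a_i1_{Q_i})\|_{L^p(\mu)},\\
\sup_{t>0}\|(a_iT_t^\nu1_{Q_i})\|_{L^{p'}(\mu)}&\le\T_\sharp\|(a_i1_{Q_i})\|_{L^{q'}(\nu)}
\end{align*}
hold. Then $\|T_\sharp\|_{L^p(\mu)\to L^q(\nu)}\simeq\T_\sharp$.
\end{theorem}

We need the infinite dimensional version of Lemma \ref{weights} from \cite[Section 2.3]{KLW}. It reads as follows. Let $Z$ be an order continuous Banach function space, and let $\Gamma$ be a family of linear operators on $Z$ with $\|(B_iz_i)\|_Z\lesssim\|(z_i)\|_Z$ for all $B_i\in\Gamma$. Given $x,y\in Z$, there is a weight $w\ge0$ such that
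\[
\|x\|_{L^2(w)}\lesssim\|x\|_Z,\qquad\|y\|_Z\lesssim\|y\|_{L^2(w)},\qquad\|Bz\|_{L^2(w)}\lesssim\|z\|_{L^2(w)}
\]
for all $B\in\Gamma$ and $z\in Z\cap L^2(w)$.

\begin{proof}
The norm of $T_\sharp$ is the supremum of the norms of the linear operators $Vf(x)=T^\mu_{t(x)}f(x)$, where the Borel function $t(x)>0$ takes finitely many values. So \eqref{MZ} gives $\T_\sharp\lesssim\|T_\sharp\|$.

For the converse we may multiply $\nu$ by a constant, so it suffices to prove $\|V\|\lesssim1$ when $\T_\sharp\le1$. Lemma \ref{separate} and the testing of $T^\mu_t$ with small $t$ give \eqref{Apq} with a constant $\lesssim1$, now also for $Q_i=R_i$. As in \eqref{AI}, the operators $\bar A_Qf=1_Ql(Q)^{-d}\int_Qf\ud\mu$ then satisfy
\begin{equation}\label{fullA}
\|(\bar A_{Q_i}f_i)\|_Y\lesssim\|(f_i)\|_X
\end{equation}
in each lattice. By Theorem \ref{main}, $\sup_t\|T^\mu_t\|\lesssim1$. From now on we use only these two facts and the first testing condition. They persist if $\nu$ is restricted to a compact set, so we assume that $\nu$ has compact support.

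Fix $V$ and let $t_0=\min t(x)$. Let $\tilde\mu=\mu\times\delta_0$, where $\delta_0$ is the Dirac mass, and let $\tilde\nu$ be the image of $\nu$ under $x\mapsto(x,t(x))$. With respect to these measures, $V$ is a singular integral on $\R^{n+1}$ with the kernel
\[
\tilde K\big((x,a),(y,b)\big)=K(x,y)\,\eta\big(|x-y|/|a-b|\big).
\]
The second factor is smooth and homogeneous of degree zero in $(x-y,a-b)\neq0$, and it vanishes for $|x-y|\le|a-b|$. So $\tilde K$ satisfies \eqref{kernel}. For this operator we have $\T+\W\lesssim1$ by the first testing condition, and $\A\lesssim1$ by \eqref{fullA}.

By \eqref{sufficient} it remains to bound $\T^*$. Fix a lattice in $\R^{n+1}$, and consider the sets $S=\{x:(x,t(x))\in\tilde Q\}$ that correspond to its cubes $\tilde Q$. By duality it suffices to prove, for such sets $S_i$ and for bounded compactly supported $f_i$, that
\begin{equation}\label{dualV}
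\big\|\big(\av{|Vf_i|}^\nu_{S_i}1_{S_i}\big)\big\|_Y\lesssim\|(f_i)\|_X .
\end{equation}

Fix finitely many lattices in $\R^n$ such that every ball lies in one of their cubes of comparable size. We apply the quoted theorem in $Z=X\oplus Y$. The family $\Gamma$ consists of the components of $T^\mu_{t_0}$, of the operators $\bar A_Q$ from these lattices, and of the operators
\[
g\mapsto\nu(S)^{-1/s}\nu(E)^{-1/s'}1_S\int_Eg\ud\nu,\qquad E\subset S,\quad\nu(E)>0.
\]
The latter are dominated by $M^{\tilde\nu}_s$, so \eqref{FS} applies to them. As $x$ and $y$ we take the square functions on the right and on the left of \eqref{dualV}. Let $v$ and $u$ be the two parts of the weight. It is then enough to show, for each $f=f_i$ and $S=S_i$, that
\begin{equation}\label{Kolm}
\big(\av{|Vf|}^\nu_S\big)^2u(S)\lesssim\|f\|_v^2 .
\end{equation}

We may assume that $f\ne0$ and $u(S)>0$. Applying $\bar A_Q$ with a large $Q$ to $|f|$, we see that $u(\R^n)<\infty$. Applying $\bar A_Q$ to $1_Q/(v+\tau)$ and letting $\tau\to0$, we get
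\[
a(x,t)^2:=t^{-2d}\,u(B(x,t))\int_{B(x,t)}v^{-1}\ud\mu\lesssim1
\]
for $x$ in the support of $u\ud\nu$.

We now follow the proof of Cotlar's inequality in \cite{NTV1}. For such $x$ put
\[
\Phi(x)^2=\sup_{t>0}\frac1{u(B(x,t))}\int_{B(x,t)}f^2v\ud\mu,
\]
so that $t^{-d}\int_{B(x,t)}|f|\ud\mu\le a(x,t)\Phi(x)$. Let $t=t(x)$, and let $j\ge0$ be the least integer for which $B=B(x,5^jt)$ satisfies $u(5B)\le5^{2d+2}u(B)$. Then $a(x,5^kt)\lesssim5^{k-j}$ for $0\le k\le j+1$, and summation over annuli gives $|T^\mu_t(1_{5B}f)(x)|\lesssim\Phi(x)$. For $z\in B$, \eqref{kernel} gives
\[
|T^\mu_t(1_{(5B)^c}f)(x)-T^\mu_{t_0}(1_{(5B)^c}f)(z)|\lesssim\Phi(x).
\]
We average over $z\in B$ with respect to $u\ud\nu$ and use the bound $\|T_{t_0}^\mu(1_{5B}f)\|_u\lesssim\|1_{5B}f\|_v\lesssim\Phi(x)u(B)^{1/2}$. The result is
\[
|Vf(x)|\lesssim\Phi(x)+\frac1{u(B)}\int_B|T^\mu_{t_0}f|\,u\ud\nu .
\]
By the Besicovitch covering theorem, $u(\{|Vf|>\tau\})\lesssim\tau^{-2}\|f\|_v^2$ for all $\tau>0$.

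Finally, the third kind of operators in $\Gamma$, applied to $1_E$, give $(\nu(E)/\nu(S))^{2/s}u(S)\lesssim u(E)$ for $E\subset S$. Hence
\[
\frac{\nu(\{x\in S:|Vf(x)|>\tau\})}{\nu(S)}\lesssim\Big(\frac{\|f\|_v}{\tau\,u(S)^{1/2}}\Big)^s .
\]
The left side is at most one and $s>1$, so integration in $\tau$ gives \eqref{Kolm}.
\end{proof}

\end{document}
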